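\documentclass{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
{\theorembodyfont{\rmfamily}\newtheorem{remark}[theorem]{Remark}}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1} }{\ \rule{0.5em}{0.5em}\smallskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\left|\mathbb{S}^{n}\right|}

\begin{document}

\title{On the best constant in the Gaffney-Sobolev inequality on submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the best constant in the Gaffney-Sobolev inequality on an arbitrary submanifold $\Sigma^{n}\subset\R^{n+m}$, $n\geq3$. For functions the result is the sharp Michael-Simon inequality
\[
\frac{n(n-2)}{4}\Sn^{2/n}\|f\|_{L^{2n/(n-2)}}^{2}\leq\int_{\Sigma}\Big(|\nabla f|^{2}+\frac{n-2}{4n}|H|^{2}f^{2}\Big),
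\]
in every codimension. For closed hypersurfaces we also show that the sphere minimizes $\int|H|^{q}$ at given area whenever $q\geq(n+1)^{1/n}$.
\end{abstract}

\section{Introduction}

On a bounded smooth domain, Gaffney inequality controls $\|\nabla\omega\|^{2}$ by $\|d\omega\|^{2}+\|\delta\omega\|^{2}+\|\omega\|^{2}$ for every $k$-form $\omega$ with vanishing tangential or normal part. Csat\'{o}, Dacorogna and Sil \cite{CDS} found out when the best constant keeps the value $1$ that it has in the whole space. This happens exactly when certain sums of principal curvatures are non-negative, and exactly when the constant is not attained.

The inequality is mostly used together with the Sobolev embedding. In $\R^{n}$, $n\geq3$, the two combine into
\[
S_{n}\|\omega\|_{L^{2^{\ast}}}^{2}\leq\|d\omega\|^{2}+\|\delta\omega\|^{2},\qquad 2^{\ast}=\frac{2n}{n-2},\quad S_{n}=\frac{n(n-2)}{4}\Sn^{2/n},
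\]
where $S_{n}$ is the sharp constant of Aubin \cite{Aubin1} and Talenti \cite{Talenti}. We ask the question of \cite{CDS} for this inequality: what exactly does curvature cost when $\R^{n}$ is replaced by a submanifold $\Sigma$ with mean curvature vector $H$? For the Gaffney step the cost is the Weitzenb\"{o}ck term $F_{k}$, which is explicit. For the Sobolev step one has the following classical result \cite{Allard}, \cite{MS}.

\begin{theorem}[Michael-Simon inequality]
There is a constant $C=C(n)$ such that, for every $n$-dimensional submanifold $\Sigma\subset\R^{n+m}$, $n\geq3$, and every $f\in C_{0}^{\infty}(\Sigma)$,
\[
\|f\|_{L^{2^{\ast}}}^{2}\leq C\int_{\Sigma}\left(|\nabla f|^{2}+|H|^{2}f^{2}\right).
\]
\end{theorem}

Our purpose is to obtain the optimal coefficients. We set $c_{n}=(n-2)/(4n)$ and, for a $k$-form $\omega$ on $\Sigma$,
\begin{equation}\label{defQ}
Q(\omega)=\|d\omega\|^{2}+\|\delta\omega\|^{2}+\int_{\Sigma}\left(c_{n}|H|^{2}|\omega|^{2}-\langle F_{k}\omega;\omega\rangle\right),
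\end{equation}
\begin{equation}\label{defS}
S(\Sigma,k)=\inf_{\omega\in C_{0}^{\infty}\setminus\{0\}}\frac{Q(\omega)}{\|\omega\|_{L^{2^{\ast}}}^{2}}.
\end{equation}
Our main result (cf. Theorem \ref{main}) is that $S(\Sigma,k)=S_{n}$ for \emph{every} submanifold, every codimension and every degree. On a closed $\Sigma$ the infimum is attained only if $\Sigma$ is a round sphere and $k=0$ or $n$. All the difficulty lies in the case $k=0$, which reads
\begin{equation}\label{sharp}
S_{n}\|f\|_{L^{2^{\ast}}}^{2}\leq\int_{\Sigma}\left(|\nabla f|^{2}+c_{n}|H|^{2}f^{2}\right).
\end{equation}
Neither $S_{n}$ nor $c_{n}$ can be improved, and (\ref{sharp}) is invariant under M\"{o}bius transformations. It has the following consequences (cf. Section \ref{applications}).\smallskip

(i) Minimal submanifolds of any codimension satisfy the Euclidean Sobolev inequality with the Euclidean constant. There are sharp counterparts in the sphere and in hyperbolic space.\smallskip

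(ii) Among closed submanifolds of given volume, the round sphere minimizes $\int|H|^{2}$ and survives longest under mean curvature flow.\smallskip

(iii) The Yamabe constant of a closed submanifold is at least that of the sphere minus $\|A^{\circ}\|_{L^{n}}^{2}$, where $A^{\circ}$ is the trace-free second fundamental form.\smallskip

(iv) Gaffney inequality holds on $\Sigma$, with an explicit constant and no zero order term, under a M\"{o}bius invariant integral condition. No convexity is needed.\smallskip

The same method gives a result for domains. If $\Omega\subset\R^{n+1}$ and the $1$-form $\omega$ equals the unit normal on $\partial\Omega$, then, by \cite{CDS}, $\|d\omega\|^{2}+\|\delta\omega\|^{2}-\|\nabla\omega\|^{2}$ is the total mean curvature of $\partial\Omega$. The sharp lower bound for this quantity in terms of the area would be the case $q=1$ of
\begin{equation}\label{Lq}
\int_{\Sigma}|H|^{q}\geq n^{q}\Sn^{q/n}|\Sigma|^{1-q/n}.
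\end{equation}
We prove (\ref{Lq}) for all closed hypersurfaces and all $q\geq(n+1)^{1/n}$ (cf. Theorem \ref{hyper}). This exponent tends to $1$ as $n\rightarrow\infty$, but we do not reach $q=1$.\smallskip

Let us turn to earlier work. Brendle \cite{Brendle1} proved an $L^{1}$ version of the Michael-Simon inequality which is sharp, for flat discs, when $m\leq2$ (see also \cite{BE}). By symmetrization it yields (\ref{sharp}) when $H=0$ and $m\leq2$. He also proved a sharp logarithmic Sobolev inequality in all codimensions \cite{Brendle2}. For minimal submanifolds of arbitrary codimension, Balogh, Krist\'{a}ly and Mester \cite{BKM} obtained a Sobolev constant which does not depend on $m$ and is asymptotically sharp as $n\rightarrow\infty$. We are not aware of a previous proof of (\ref{sharp}) when $H=0$ and $m\geq3$, or for general $H$, even when $m=1$.

Inequality (\ref{Lq}) with $q=n$ is due to Willmore and Chen \cite{Chen}. With $q=1$ it is Minkowski inequality, known for star-shaped mean convex domains \cite{GL} and for outward minimizing ones (Huisken, see \cite{AFM}). For $n=2$ the case $q=1$, conjectured in \cite{DHMT}, was recently settled by Fogagnolo-Mazzieri \cite{FM}, Li-Li \cite{LL} and in \cite{MW}. For $n\geq3$ it is, as far as we know, still open, even for mean convex domains.\smallskip

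Our proof combines three known ideas. As in \cite{CDS}, and in Aubin's work on the Yamabe problem \cite{Aubin2}, a constant worse than the flat one must be attained. As in Almgren \cite{Almgren}, we apply a Gauss map argument to the minimizer, using its Euler-Lagrange equation. That argument is the Alexandrov-Bakelman-Pucci method of Cabr\'{e} \cite{Cabre}, in the form given to it for submanifolds by Brendle \cite{Brendle1}, \cite{Brendle2}. What is new is the choice of $f^{-2/(n-2)}$ as potential, together with the identity of Lemma \ref{integral}. For a suitable power weight (such weights also occur in \cite{BKM}), this identity makes the mean curvature cancel exactly.

\section{Notations}

Unless otherwise stated, $n\geq3$ and $m\geq1$.\smallskip

\emph{(i)} $\Sigma$ is a smooth connected $n$-manifold without boundary, immersed in $\R^{n+m}$ and endowed with the induced metric $g$. It need not be complete or orientable. We call it \emph{closed} if it is compact. Its volume is $|\Sigma|$, and $\mathbb{S}^{n}$ is the unit sphere of $\R^{n+1}$.\smallskip

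\emph{(ii)} $N_{x}$ is the normal space at $x$, $A$ is the second fundamental form, $H=\operatorname{tr}A$ and $A^{\circ}=A-gH/n$. Thus $|H|=n$ on $\mathbb{S}^{n}$. For $y\in N_{x}$ we write $A^{y}=\langle A;y\rangle$. If $\xi\in\R^{n+m}$ has tangential part $\xi^{\top}$ and normal part $\xi^{\perp}$, then, on $\Sigma$,
\begin{equation}\label{linear}
\nabla\langle\xi;x\rangle=\xi^{\top}\quad\text{and}\quad\nabla^{2}\langle\xi;x\rangle=A^{\xi^{\perp}}.
\end{equation}

\emph{(iii)} $\|\cdot\|$ is the $L^{2}$-norm and $t_{+}=\max\{t,0\}$.\smallskip

\emph{(iv)} The Weitzenb\"{o}ck operator $F_{k}$ (cf. the Appendix) is such that, for compactly supported $k$-forms,
\begin{equation}\label{bochner}
\|d\omega\|^{2}+\|\delta\omega\|^{2}=\|\nabla\omega\|^{2}+\int_{\Sigma}\langle F_{k}\omega;\omega\rangle.
\end{equation}
Consequently
\begin{equation}\label{Qgrad}
Q(\omega)=\|\nabla\omega\|^{2}+c_{n}\int_{\Sigma}|H|^{2}|\omega|^{2}.
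\end{equation}

\emph{(v)} An \emph{admissible domain} $D$ is $\Sigma$ itself if $\Sigma$ is closed, and otherwise a connected, relatively compact, open subset of $\Sigma$ with smooth boundary. Every compact subset of $\Sigma$ lies in an admissible domain. We let
\[
\mu(D)=\inf_{f\in W_{0}^{1,2}(D)\setminus\{0\}}\frac{Q(f)}{\|f\|_{L^{2^{\ast}}}^{2}}\geq0.
\]

\section{Some generalities}

The two propositions of this section are standard. The first one says that the flat constant cannot be exceeded.

\begin{proposition}\label{upper}
For every $0\leq k\leq n$,
\[
S(\Sigma,0)\leq S(\Sigma,k)\leq S_{n}.
\]
\end{proposition}

\begin{proof}
The first inequality follows from (\ref{Qgrad}) and Kato inequality $|\nabla|\omega||\leq|\nabla\omega|$. For the second one, take normal coordinates $z$ at a point of $\Sigma$, a function $\varphi\in C_{0}^{\infty}(\R^{n})$ and
\[
\omega_{\epsilon}=\varphi(z/\epsilon)\,dz^{1}\wedge\cdots\wedge dz^{k}.
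\]
As $\epsilon\rightarrow0$, (\ref{Qgrad}) gives
\[
\epsilon^{2-n}Q(\omega_{\epsilon})\rightarrow\|\nabla\varphi\|_{L^{2}(\R^{n})}^{2}\quad\text{and}\quad\epsilon^{2-n}\|\omega_{\epsilon}\|_{L^{2^{\ast}}}^{2}\rightarrow\|\varphi\|_{L^{2^{\ast}}(\R^{n})}^{2}.
\]
The infimum over $\varphi$ of the quotient of these limits is $S_{n}$.
\end{proof}

The second one goes back to Aubin \cite{Aubin2}.

\begin{proposition}\label{existence}
Let $D$ be an admissible domain.\smallskip

\emph{(i)} If $\mu(D)<S_{n}$, then $\mu(D)$ is attained.\smallskip

\emph{(ii)} Let $f\geq0$ be a minimizer and $V=\int_{D}f^{2^{\ast}}$. Then $f$ is smooth and positive in $D$, tends to $0$ at $\partial D$, and
\begin{equation}\label{EL}
-\Delta f+c_{n}|H|^{2}f=\mu(D)\,V^{-2/n}f^{2^{\ast}-1}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1.} Write $\mu=\mu(D)$ and let $f_{j}$ be a minimizing sequence with $\|f_{j}\|_{L^{2^{\ast}}}=1$. It is bounded in $W_{0}^{1,2}(D)$. Up to a subsequence, it converges to some $f$ weakly in $W^{1,2}$, strongly in $L^{2}$ and almost everywhere. Set $g_{j}=f_{j}-f$ and $t=\int_{D}|f|^{2^{\ast}}$. The Brezis-Lieb lemma \cite{BL} gives $\int_{D}|g_{j}|^{2^{\ast}}\rightarrow1-t$, and weak convergence gives
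\[
Q(f_{j})=Q(f)+\|\nabla g_{j}\|^{2}+o(1).
\]
By Aubin's inequality \cite{Aubin1}, for every $\epsilon>0$ there is $C_{\epsilon}$ such that
\[
(S_{n}-\epsilon)\|u\|_{L^{2^{\ast}}}^{2}\leq\|\nabla u\|^{2}+C_{\epsilon}\|u\|^{2},\quad\forall\,u\in W_{0}^{1,2}(D).
\]
Applying it to $g_{j}$, we obtain
\[
\mu\geq Q(f)+S_{n}(1-t)^{2/2^{\ast}}\geq\mu\,t^{2/2^{\ast}}+S_{n}(1-t)^{2/2^{\ast}}.
\]
Since $t^{2/2^{\ast}}+(1-t)^{2/2^{\ast}}\geq1$ and $0\leq\mu<S_{n}$, this forces $t=1$. Hence $Q(f)\leq\mu$, which proves (i).\smallskip

\emph{Step 2.} A minimizer $f\geq0$ is a weak solution of (\ref{EL}). By the regularity theorem of Trudinger and Brezis-Kato (see \cite{Struwe}, Appendix B), $f$ belongs to $C^{2}(D)\cap C^{0}(\overline{D})$ and vanishes on $\partial D$. The strong maximum principle shows that $f>0$ in $D$, and then $f$ is smooth.
\end{proof}

\section{The main theorem}

\subsection{Statement of the theorem}

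\begin{theorem}\label{main}
Let $n\geq3$, $m\geq1$, $0\leq k\leq n$ and let $\Sigma^{n}$ be immersed in $\R^{n+m}$. Then $S(\Sigma,k)=S_{n}$. In particular, for every compactly supported $k$-form $\omega$,
\[
S_{n}\|\omega\|_{L^{2^{\ast}}}^{2}\leq\|d\omega\|^{2}+\|\delta\omega\|^{2}+\int_{\Sigma}\Big(\frac{n-2}{4n}|H|^{2}|\omega|^{2}-\langle F_{k}\omega;\omega\rangle\Big).
\]
If $\Sigma$ is closed, the following statements are equivalent.\smallskip

\emph{(i)} The infimum in (\ref{defS}) is attained in $W^{1,2}(\Sigma;\Lambda^{k})$.\smallskip

\emph{(ii)} $\Sigma$ is a round sphere and $k=0$ or $k=n$.
\end{theorem}

\begin{remark}\label{remmain}
\emph{(i)} The constant $c_{n}$ is optimal. Indeed, on $\mathbb{S}^{n}$,
\[
Q(1)=c_{n}n^{2}\Sn=S_{n}\|1\|_{L^{2^{\ast}}}^{2}.
\]

\emph{(ii)} If $F_{k}\geq c_{n}|H|^{2}$, then the inequality of $\R^{n}$, namely $S_{n}\|\omega\|_{L^{2^{\ast}}}^{2}\leq\|d\omega\|^{2}+\|\delta\omega\|^{2}$, holds unchanged on $\Sigma$. For a hypersurface with principal curvatures $\gamma_{i}$ the condition reads
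\[
\Big(\sum_{i\in I}\gamma_{i}\Big)\Big(\sum_{j\notin I}\gamma_{j}\Big)\geq c_{n}|H|^{2}\quad\text{for every set }I\text{ of }k\text{ indices}.
\]
It involves the same sums of curvatures as the criterion of \cite{CDS}.
\end{remark}

\subsection{An explicit integral}

We define $C_{n,m}$ by
\[
C_{n,m}\int_{\R^{m}}\left(1+|y|^{2}\right)^{-n-m/2}dy=2^{n}.
\]

\begin{lemma}\label{integral}
Let $a\in\R$, $h\in\R^{m}$ and $s>0$. Then
\begin{equation}\label{identity}
C_{n,m}\int_{\R^{m}}\frac{\left(a+\langle h;y\rangle\right)_{+}^{n}}{\left(s^{2}+|y|^{2}\right)^{n+m/2}}\,dy=\left(\frac{a+\sqrt{a^{2}+s^{2}|h|^{2}}}{s^{2}}\right)^{n}.
\end{equation}
In particular the integral on the left, multiplied by $C_{n,m}$, is at most $1$ whenever $2a\leq s^{2}-|h|^{2}$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Replacing $y$ by $sy$, we may assume that $s=1$. The case $h=0$ is the definition of $C_{n,m}$, so let $b=|h|>0$. Write $y=(t,y^{\prime})$, where $t$ is the coordinate along $h$. Integration in $y^{\prime}$ turns the weight into a constant multiple of $(1+t^{2})^{-n-1/2}$. It is therefore enough to prove that
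\begin{equation}\label{oneD}
I=\int_{\R}\frac{(a+bt)_{+}^{n}}{(1+t^{2})^{n+1/2}}\,dt=\Big(\frac{r+a}{2}\Big)^{n}\int_{\R}\frac{dz}{(1+z^{2})^{n+1/2}},
\end{equation}
where $r=\sqrt{a^{2}+b^{2}}$.\smallskip

\emph{Step 2.} Set $a+bt=\tau^{2}$ with $\tau>0$. Then
\[
b^{2}(1+t^{2})=\tau^{4}-2a\tau^{2}+r^{2}=\tau^{2}\left[\left(\tau-r/\tau\right)^{2}+2(r-a)\right].
\]
With $G(z)=\left[z^{2}+2(r-a)\right]^{-n-1/2}$ this gives
\[
I=2b^{2n}\int_{0}^{\infty}G\left(\tau-r/\tau\right)d\tau.
\]
Since $G$ is even, the substitution $\tau\rightarrow r/\tau$ shows that the last integral does not change when $d\tau$ is replaced by $r\tau^{-2}d\tau$. Adding the two expressions, we find
\[
I=b^{2n}\int_{0}^{\infty}G\left(\tau-r/\tau\right)\left(1+r\tau^{-2}\right)d\tau=b^{2n}\int_{\R}G(z)\,dz=\frac{b^{2n}}{2^{n}(r-a)^{n}}\int_{\R}\frac{dz}{(1+z^{2})^{n+1/2}}.
\]
As $b^{2}=(r-a)(r+a)$, this is (\ref{oneD}).\smallskip

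\emph{Step 3.} The left-hand side of (\ref{identity}) is non-decreasing in $a$. When $2a=s^{2}-|h|^{2}$, the square root equals $(s^{2}+|h|^{2})/2$, so the right-hand side equals $1$.
\end{proof}

\subsection{The contact set}

The next lemma is the form of the Alexandrov-Bakelman-Pucci method used in \cite{Brendle1}, \cite{Brendle2}. It holds for every $n\geq2$.

\begin{lemma}\label{contact}
Let $D$ be an admissible domain and $v\in C^{2}(D)$. If $\partial D\neq\emptyset$, assume that $v\rightarrow+\infty$ at $\partial D$. Then, for every Borel function $\rho\geq0$ on $\R^{n+m}$,
\begin{equation}\label{ABP}
\int_{\R^{n+m}}\rho\leq\int_{D}\int_{N_{x}}\rho\left(\nabla v(x)+y\right)\Big(\frac{\Delta v(x)-\langle H(x);y\rangle}{n}\Big)_{+}^{n}dy\,dx.
\end{equation}
If both sides are finite and equal, then $A^{\circ}(x)=0$ for almost every $x$ at which the inner integral is positive.
\end{lemma}

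\begin{proof}
\emph{Step 1.} On the normal bundle of $D$ define
\[
\Phi(x,y)=\nabla v(x)+y,\qquad B(x,y)=\nabla^{2}v(x)-A^{y}(x),
\]
and let $\Gamma$ be the set where $B\geq0$. Let $\xi\in\R^{n+m}$. The function $v-\langle\xi;x\rangle$ attains its minimum at some $x\in D$. By (\ref{linear}), $\nabla v(x)=\xi^{\top}$ and $B(x,\xi^{\perp})\geq0$. Hence $\Phi(\Gamma)=\R^{n+m}$.\smallskip

\emph{Step 2.} Fix $(x,y)$. Choose an orthonormal basis $e_{i}$ of the tangent space, and an orthonormal normal frame $\nu_{\alpha}$ whose normal covariant derivatives vanish at $x$. In the corresponding coordinates the derivative of $\Phi$ along $y^{\alpha}$ is $\nu_{\alpha}$, while its derivative along $e_{i}$ has tangential part $Be_{i}$. The differential of $\Phi$ is thus block triangular, with determinant $\det B$. The area formula gives
\[
\int_{\R^{n+m}}\rho\leq\int_{\Gamma}\rho(\Phi)\det B.
\]
On $\Gamma$ we have $\det B\leq(\operatorname{tr}B/n)^{n}$, and $\operatorname{tr}B=\Delta v-\langle H;y\rangle$. This proves (\ref{ABP}).\smallskip

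\emph{Step 3.} Assume equality. Then almost every $(x,y)$ at which the integrand of (\ref{ABP}) is positive belongs to $\Gamma$ and satisfies $\det B=(\operatorname{tr}B/n)^{n}$. At such a point $B$ is a multiple of $g$. Therefore, for almost every $x$ with positive inner integral, the trace-free part of $B(x,y)$ vanishes for $y$ in a set of positive measure. It is an affine function of $y$ with linear part $-\langle A^{\circ}(x);y\rangle$, so $A^{\circ}(x)=0$.
\end{proof}

Combining the two lemmas, we get the key estimate.

\begin{proposition}\label{volume}
Let $D$ be an admissible domain. Let $f$ be smooth and positive in $D$, tend to $0$ at $\partial D$, and satisfy
\begin{equation}\label{sub}
-\Delta f+c_{n}|H|^{2}f\leq\frac{n(n-2)}{4}\,f^{2^{\ast}-1}.
\end{equation}
Then $\int_{D}f^{2^{\ast}}\geq\Sn$. If equality holds, then $A^{\circ}=0$ in $D$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Write $f=v^{-(n-2)/2}$. Then $f^{2^{\ast}}=v^{-n}$, $v\rightarrow+\infty$ at $\partial D$ and
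\[
-\Delta f+c_{n}|H|^{2}f=\frac{n-2}{2}\,f^{2^{\ast}-1}\Big(v\Delta v-\frac{n}{2}|\nabla v|^{2}+\frac{v^{2}|H|^{2}}{2n}\Big).
\]
At a point $x\in D$ set
\[
a=\frac{v\Delta v}{n},\qquad h=-\frac{vH}{n}\in N_{x},\qquad s^{2}=1+|\nabla v|^{2}.
\]
With this notation (\ref{sub}) says precisely that
\begin{equation}\label{ash}
2a\leq s^{2}-|h|^{2}.
\end{equation}

\emph{Step 2.} We choose
\[
\rho(\xi)=C_{n,m}\left(1+|\xi|^{2}\right)^{-n-m/2}.
\]
Integrating first in the last $m$ variables, and recognizing the Jacobian of the stereographic projection, we find
\[
\int_{\R^{n+m}}\rho=\int_{\R^{n}}\Big(\frac{2}{1+|p|^{2}}\Big)^{n}dp=\Sn.
\]
Since $\nabla v$ and $y$ are orthogonal, the inner integral in (\ref{ABP}) is
\[
v^{-n}\,C_{n,m}\int_{N_{x}}\frac{\left(a+\langle h;y\rangle\right)_{+}^{n}}{\left(s^{2}+|y|^{2}\right)^{n+m/2}}\,dy.
\]
By (\ref{ash}) and Lemma \ref{integral} it is at most $v^{-n}=f^{2^{\ast}}$. Lemma \ref{contact} now gives $\Sn\leq\int_{D}f^{2^{\ast}}$.\smallskip

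\emph{Step 3.} In case of equality, (\ref{ABP}) is an equality and its inner integral equals $f^{2^{\ast}}>0$ almost everywhere. By Lemma \ref{contact}, $A^{\circ}=0$ almost everywhere, and thus everywhere.
\end{proof}

\subsection{Proof of the main theorem}

We use the classical fact that a closed connected immersed submanifold with $A^{\circ}=0$, of dimension $n\geq2$, is an embedded round sphere.\smallskip

\begin{proof}
(Theorem \ref{main}). \emph{Step 1: the value of the constant.} By Proposition \ref{upper} it is enough to show that $S(\Sigma,0)\geq S_{n}$. If this fails, some admissible domain $D$ has $\mu(D)<S_{n}$. Proposition \ref{existence} provides a minimizer $f$, which we may replace by $|f|$. Since
\[
\mu(D)\Sn^{-2/n}<\frac{n(n-2)}{4},
\]
we can multiply $f$ by a positive constant so that $V=\int_{D}f^{2^{\ast}}$ satisfies
\[
V<\Sn\quad\text{and}\quad\mu(D)\,V^{-2/n}\leq\frac{n(n-2)}{4}.
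\]
Then (\ref{EL}) implies (\ref{sub}), and Proposition \ref{volume} gives $V\geq\Sn$. This is a contradiction.\smallskip

\emph{Step 2: (i) $\Rightarrow$ (ii).} Let $\Sigma$ be closed and let $\omega$ be a minimizer, normalized by $\int_{\Sigma}|\omega|^{2^{\ast}}=\Sn$. By Kato inequality and Step 1, $f=|\omega|$ is a minimizer for $\mu(\Sigma)=S_{n}$ and $|\nabla f|=|\nabla\omega|$ almost everywhere. By Proposition \ref{existence}, $f$ is smooth, positive and satisfies (\ref{sub}) with equality. The equality case of Proposition \ref{volume} shows that $\Sigma$ is a round sphere, say of radius $r$.

The form $\theta=\omega/f$ has unit length, so $|\nabla\omega|^{2}=|\nabla f|^{2}+f^{2}|\nabla\theta|^{2}$. Hence $\theta$ is parallel, and (\ref{bochner}) gives $\int_{\Sigma}\langle F_{k}\theta;\theta\rangle=0$. On the sphere $F_{k}=k(n-k)/r^{2}$, so $k=0$ or $k=n$.\smallskip

\emph{Step 3: (ii) $\Rightarrow$ (i).} The quotient in (\ref{defS}) is invariant under dilations of $\Sigma$. By (\ref{Qgrad}) and Remark \ref{remmain} (i), the constant function and the volume form are minimizers.
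\end{proof}

\section{Some applications}\label{applications}

Let $R$ be the scalar curvature of $\Sigma$. If the ambient space has constant curvature $K$, Gauss equation reads
\begin{equation}\label{gauss}
R+|A^{\circ}|^{2}=\frac{n-1}{n}|H|^{2}+n(n-1)K.
\end{equation}

\begin{corollary}
Let $\Sigma^{n}$ be immersed, with any codimension, in the Euclidean space ($K=0$), the unit sphere ($K=1$) or the hyperbolic space ($K=-1$). Then, for every $f\in C_{0}^{\infty}(\Sigma)$,
\[
S_{n}\|f\|_{L^{2^{\ast}}}^{2}\leq\int_{\Sigma}\Big(|\nabla f|^{2}+\frac{n-2}{4n}|H|^{2}f^{2}+\frac{n(n-2)}{4}Kf^{2}\Big).
\]
In particular $S_{n}\|f\|_{L^{2^{\ast}}}^{2}\leq\|\nabla f\|^{2}$ on every minimal submanifold of $\R^{n+m}$.
\end{corollary}

\begin{proof}
By (\ref{gauss}) the right-hand side equals
\[
\int_{\Sigma}\Big(|\nabla f|^{2}+\frac{n-2}{4(n-1)}\left(R+|A^{\circ}|^{2}\right)f^{2}\Big).
\]
Multiply the ambient metric by $\varphi^{4/(n-2)}$ and divide $f$ by $\varphi$. This integral and $\|f\|_{L^{2^{\ast}}}$ are unchanged, by the covariance of the conformal Laplacian and of $A^{\circ}$. The hyperbolic space is conformal to a Euclidean ball, and the sphere minus a point not on $\Sigma$ is conformal to the Euclidean space. So the claim reduces to (\ref{sharp}).
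\end{proof}

\begin{corollary}
Let $\Sigma^{n}$ be closed and immersed in $\R^{n+m}$.\smallskip

\emph{(i)} Inequality (\ref{Lq}) holds with $q=2$, with equality only for round spheres.\smallskip

\emph{(ii)} If a smooth mean curvature flow starting from $\Sigma$ exists on $[0,T)$, then
\[
T\leq\frac{1}{2n}\Big(\frac{|\Sigma|}{\Sn}\Big)^{2/n},
\]
which is the extinction time of the sphere with the same volume.\smallskip

\emph{(iii)} The Yamabe constant of $\Sigma$ satisfies
\[
\inf_{f\neq0}\frac{\int_{\Sigma}\big(\frac{4(n-1)}{n-2}|\nabla f|^{2}+Rf^{2}\big)}{\|f\|_{L^{2^{\ast}}}^{2}}\geq n(n-1)\Sn^{2/n}-\|A^{\circ}\|_{L^{n}}^{2}.
\]
\end{corollary}

\begin{proof}
For (i) take $f=1$ in Theorem \ref{main}. Along the flow $\frac{d}{dt}|\Sigma_{t}|=-\int_{\Sigma_{t}}|H|^{2}$, so (i) gives $\frac{d}{dt}(|\Sigma_{t}|/\Sn)^{2/n}\leq-2n$, which proves (ii). In (iii) the numerator equals $\frac{4(n-1)}{n-2}Q(f)-\int_{\Sigma}|A^{\circ}|^{2}f^{2}$, by (\ref{gauss}). We conclude with (\ref{sharp}) and H\"{o}lder inequality.
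\end{proof}

We now come back to Gaffney inequality itself.

\begin{corollary}\label{gaffney}
Let $\Sigma^{n}$ be immersed in $\R^{n+m}$ and $1\leq k\leq n-1$. Assume that
\[
\eta=\frac{2\,\|A^{\circ}\|_{L^{n}}^{2}}{(n-2)\Sn^{2/n}}\leq\frac{2k(n-k)}{n^{2}}.
\]
Then, for every compactly supported $k$-form $\omega$,
\[
\|\nabla\omega\|^{2}\leq\frac{1}{1-\eta}\left(\|d\omega\|^{2}+\|\delta\omega\|^{2}\right).
\]
If $\Sigma$ is closed, it carries no non-zero harmonic $k$-field.
\end{corollary}

\begin{proof}
Let $\kappa=k(n-k)/n^{2}$, so that $\eta\leq2\kappa\leq1/2$. Lemma \ref{weitz}, H\"{o}lder inequality and Theorem \ref{main} give
\[
\int_{\Sigma}\langle F_{k}\omega;\omega\rangle\geq\frac{\kappa}{2}\int_{\Sigma}|H|^{2}|\omega|^{2}-\frac{n}{2}\|A^{\circ}\|_{L^{n}}^{2}\|\omega\|_{L^{2^{\ast}}}^{2}\geq\frac{\kappa}{2}\int_{\Sigma}|H|^{2}|\omega|^{2}-\eta\,Q(\omega).
\]
By (\ref{bochner}) and (\ref{Qgrad}) we deduce that
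\[
\|d\omega\|^{2}+\|\delta\omega\|^{2}\geq(1-\eta)\|\nabla\omega\|^{2}+\Big(\frac{\kappa}{2}-\eta\,c_{n}\Big)\int_{\Sigma}|H|^{2}|\omega|^{2}.
\]
The last coefficient is positive, because $c_{n}<1/4$. This proves the inequality. If $d\omega=0$ and $\delta\omega=0$, it also gives $Q(\omega)=0$, and thus $\omega=0$.
\end{proof}

We do not claim that the threshold in Corollary \ref{gaffney} is optimal.

\section{The case of hypersurfaces}

In codimension one the exponent in (\ref{Lq}) can be taken below $2$. In this section $n\geq2$ and
\[
q_{n}=(n+1)^{1/n}.
\]

\begin{theorem}\label{hyper}
Let $\Sigma^{n}$ be closed and immersed in $\R^{n+1}$, and let $q\geq q_{n}$. Then
\[
\int_{\Sigma}|H|^{q}\geq n^{q}\Sn^{q/n}|\Sigma|^{1-q/n},
\]
with equality if and only if $\Sigma$ is a round sphere.
\end{theorem}

The role of Lemma \ref{integral} is now played by the following one.

\begin{lemma}\label{oneDq}
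Let $q=q_{n}$, $b\geq0$ and
\[
a=\frac{n}{n+1}\cdot\frac{1-b^{q}}{q}.
\]
Then
\[
\int_{-1}^{1}(a+bt)_{+}^{n}\,dt\leq\frac{1}{n+1},
\]
and the inequality is strict if $b\notin\{0,1\}$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $b_{1}=(n+1)^{-(n+1)/n}$ and $\beta=\max\{b,b_{1}\}$. For fixed $a$ the integral is an even convex function of $b$, so it is non-decreasing for $b\geq0$. Hence
\[
\int_{-1}^{1}(a+bt)_{+}^{n}\,dt\leq\int_{-\infty}^{1}(a+\beta t)_{+}^{n}\,dt=\frac{(a+\beta)_{+}^{n+1}}{(n+1)\beta}.
\]
It is therefore enough to show that
\[
\psi(b)=\beta^{1/(n+1)}-\beta-\frac{n}{n+1}\cdot\frac{1-b^{q}}{q}
\]
vanishes at $0$ and $1$ and is positive elsewhere.\smallskip

\emph{Step 2.} We have $b_{1}^{1/(n+1)}=1/q$ and $b_{1}=1/((n+1)q)$. Thus, on $[0,b_{1}]$,
\[
\psi(b)=\frac{n\,b^{q}}{(n+1)q},
\]
and the claim holds there. For $b\geq b_{1}$,
\[
\psi^{\prime}(b)=\frac{b^{-n/(n+1)}+n\,b^{q-1}}{n+1}-1,
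\]
which is a strictly convex function of $\log b$. Moreover $\psi^{\prime}(b_{1})>0$, $\psi^{\prime}(1)=0$ and $\psi(b_{1})>0=\psi(1)$, so $\psi^{\prime}$ is negative somewhere in $(b_{1},1)$. It follows that there is $b_{2}\in(b_{1},1)$ such that $\psi$ is strictly increasing on $[b_{1},b_{2}]$, strictly decreasing on $[b_{2},1]$ and strictly increasing on $[1,\infty)$. This proves the claim.
\end{proof}

\begin{proof}
(Theorem \ref{hyper}). \emph{Step 1.} Spheres clearly give equality. By H\"{o}lder inequality it is enough to treat $q=q_{n}$. Let $b=|H|/n$, which is not identically zero since $\Sigma$ is closed. After a dilation we may assume that $\int_{\Sigma}b^{q}=|\Sigma|$, and we then have to prove that $|\Sigma|\geq\Sn$.

Define $a$ as in Lemma \ref{oneDq}. It is a Lipschitz function with mean value zero, so there is $v\in C^{2}(\Sigma)$ with $\Delta v=na$. We apply Lemma \ref{contact}, with $\rho$ the characteristic function of the unit ball of $\R^{n+1}$. Since $|\nabla v+y|\leq1$ implies $|y|\leq1$, we obtain
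\[
\frac{\Sn}{n+1}\leq\int_{\Sigma}\int_{-1}^{1}(a+bt)_{+}^{n}\,dt\,dx\leq\frac{|\Sigma|}{n+1}.
\]

\emph{Step 2.} If equality holds, Lemma \ref{oneDq} shows that the continuous function $b$ takes only the values $0$ and $1$. As $\Sigma$ is connected, $b\equiv1$ and $v$ is constant. The inner integral in (\ref{ABP}) is then positive everywhere, so $A^{\circ}=0$ by Lemma \ref{contact}, and $\Sigma$ is a round sphere.
\end{proof}

This gives a remainder term in the inequality $\|\nabla\omega\|^{2}\leq\|d\omega\|^{2}+\|\delta\omega\|^{2}$ of \cite{CDS}.

\begin{corollary}
Let $\Omega\subset\R^{n+1}$ be a bounded open smooth set whose boundary is connected and has non-negative mean curvature. Let $\Lambda=\max|H|$ and define $r$ by $|\partial\Omega|=\Sn r^{n}$. Then every $1$-form $\omega\in C^{1}(\overline{\Omega};\Lambda^{1})$ with $\nu\wedge\omega=0$ on $\partial\Omega$, where $\nu$ is the outward unit normal, satisfies
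\[
\|\nabla\omega\|^{2}+\frac{n\,|\partial\Omega|}{r}\Big(\frac{n}{r\Lambda}\Big)^{q_{n}-1}\min_{\partial\Omega}|\omega|^{2}\leq\|d\omega\|^{2}+\|\delta\omega\|^{2}.
\]
Equality holds if $\Omega$ is a ball and $|\omega|$ is constant on $\partial\Omega$.
\end{corollary}

\begin{proof}
By the identity in the appendix of \cite{CDS},
\[
\|d\omega\|^{2}+\|\delta\omega\|^{2}-\|\nabla\omega\|^{2}=\int_{\partial\Omega}|H|\,|\omega|^{2}.
\]
Theorem \ref{hyper} gives $\int_{\partial\Omega}|H|\geq\Lambda^{1-q_{n}}\int_{\partial\Omega}|H|^{q_{n}}\geq\Lambda^{1-q_{n}}(n/r)^{q_{n}}|\partial\Omega|$, with equality for balls.
\end{proof}

\section{Appendix: the Weitzenb\"{o}ck term of a submanifold}

Let $\nu_{1},\cdots,\nu_{m}$ be an orthonormal basis of $N_{x}$. Gauss equation writes the curvature tensor of $\Sigma$ as a sum of $m$ terms, one for each $A^{\nu_{\alpha}}$, and $F_{k}$ depends linearly on this tensor. This leads to the following description (see Savo \cite{Savo}). We have $F_{k}=F_{k}^{1}+\cdots+F_{k}^{m}$. If $E_{1},\cdots,E_{n}$ is an orthonormal basis of eigenvectors of $A^{\nu_{\alpha}}$, with eigenvalues $\gamma_{1},\cdots,\gamma_{n}$, then
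\begin{equation}\label{Fk}
F_{k}^{\alpha}E_{I}=\Big(\sum_{i\in I}\gamma_{i}\Big)\Big(\sum_{j\notin I}\gamma_{j}\Big)E_{I},\qquad E_{I}=E_{i_{1}}\wedge\cdots\wedge E_{i_{k}},\quad I=\{i_{1},\cdots,i_{k}\}.
\end{equation}

\begin{lemma}\label{weitz}
Let $1\leq k\leq n-1$ and $\kappa=k(n-k)/n^{2}$. Then
\[
\langle F_{k}\omega;\omega\rangle\geq\Big(\frac{\kappa}{2}|H|^{2}-\frac{n}{2}|A^{\circ}|^{2}\Big)|\omega|^{2}.
\]
\end{lemma}

\begin{proof}
Fix $\alpha$ and $I$. Let $\gamma=\gamma_{1}+\cdots+\gamma_{n}$ and $t=\sum_{i\in I}\gamma_{i}-k\gamma/n$. Denoting by $\chi_{I}$ the characteristic function of $I$, we get from Cauchy-Schwarz inequality that
\[
t^{2}=\Big(\sum_{i=1}^{n}\Big(\chi_{I}(i)-\frac{k}{n}\Big)\Big(\gamma_{i}-\frac{\gamma}{n}\Big)\Big)^{2}\leq n\kappa\left|\langle A^{\circ};\nu_{\alpha}\rangle\right|^{2}.
\]
Since $(n-2k)^{2}/n^{2}=1-4\kappa$, the eigenvalue in (\ref{Fk}) is
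\[
\kappa\gamma^{2}+\frac{n-2k}{n}\,\gamma t-t^{2}\geq\frac{\kappa}{2}\gamma^{2}-\Big(\frac{1-4\kappa}{2\kappa}+1\Big)t^{2}\geq\frac{\kappa}{2}\langle H;\nu_{\alpha}\rangle^{2}-\frac{n}{2}\left|\langle A^{\circ};\nu_{\alpha}\rangle\right|^{2}.
\]
Summing over $\alpha$ gives the result.
\end{proof}

\end{document}
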